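\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\CM}{CM}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gldim}{gl.dim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\pd}{pd}
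\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\repdim}{rep.dim}

\begin{document}

\title{Finiteness of representation dimension for surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete reduced Cohen--Macaulay surface singularity has finite representation dimension if and only if its normalisation has rational singularities. In that case every Cohen--Macaulay module is a summand of one whose endomorphism ring has finite global dimension. We also determine, in all dimensions, the complete reduced local rings with algebraically closed residue field over which Iyama's finiteness theorem holds for every finitely generated module.
\end{abstract}

\maketitle

\section{Introduction}

For an Artin algebra, Auslander~\cite{Auslander} defined the representation dimension to be the least global dimension of the endomorphism ring of a generator-cogenerator. Iyama~\cite{Iyama03} showed that this number is finite by proving something stronger: \emph{every} finitely generated module is a direct summand of one whose endomorphism ring has finite global dimension. He went on to treat lattices over orders of Krull dimension one~\cite{Iyama04}. Following Iyama~\cite{Iyama07} and Leuschke~\cite{Leuschke}, the definition extends to a complete Cohen--Macaulay local ring $R$ with canonical module $\omega$ by setting
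\[
\repdim R:=\inf\big\{\gldim\End_R(R\oplus\omega\oplus M) : M\in \CM R\big\},
\]
where $\CM R$ is the category of maximal Cohen--Macaulay modules. This raises the problem of when the finiteness theorem survives beyond dimension one. It does so for rings of finite Cohen--Macaulay type~\cite{Iyama07,Leuschke}. It cannot do so always, because Dao--Iyama--Takahashi--Vial~\cite{DITV} proved that a normal surface singularity has a faithful module whose endomorphism ring has finite global dimension precisely when it is rational. Their theorem provides one such module, but does not allow one to prescribe a summand. The distinction is greater still for the non-normal rings studied by Dao--Faber--Ingalls~\cite{DFI}, where a module coming from the normalisation is not even a generator.

In this article we solve the problem for reduced rings of dimension two. Our main result reads as follows.

\begin{theorem}
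\label{thm:main}
Let $R$ be a complete reduced Cohen--Macaulay local ring of dimension two with algebraically closed residue field. The following are equivalent:
\begin{enumerate}
\item[(i)] $\repdim R<\infty$;
\item[(ii)] for every $N\in\CM R$ there exists $N'\in\CM R$ with $\gldim\End_R(N\oplus N')<\infty$;
\item[(iii)] the normalisation of $R$ has rational singularities.
\end{enumerate}
\end{theorem}

The argument falls into two parts. The first is categorical. Iyama repeatedly multiplies a module by the radical of its endomorphism ring, a process which need not stop in dimension two. We attach to each module $X$ a module $FX$ of dimension at most one which measures a defect of $X$, and we run the process on $FX$ instead. Provided that suitable quotients of $FX$ can be realised by modifying $X$, this reduces the problem to modules without the defect (Theorem~\ref{thm:reduction}).

The second part chooses the functors. The first choice compares a module with its reflexive hull over the normalisation. The second measures the failure of a module over a rational singularity to be a sum of duals of the special modules of Wunram~\cite{Wunram}. Only finitely many indecomposable modules are left after these two steps. One further functor removes torsion, and this leads to a classification in all dimensions.

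\begin{theorem}
\label{thm:all}
Let $R$ be a complete reduced local ring with algebraically closed residue field. The following are equivalent:
\begin{enumerate}
\item[(i)] every finitely generated $R$-module is a direct summand of a finitely generated module whose endomorphism ring has finite global dimension;
\item[(ii)] either $\dim R\leq 1$, or $\dim R=2$ and the normalisation of $R$ has rational singularities.
\end{enumerate}
\end{theorem}

For Cohen--Macaulay modules the method also gives positive results in higher dimensions.

\begin{theorem}
\label{thm:higher}
Let $R$ be a complete Cohen--Macaulay normal local domain of dimension $d\geq 2$, let $M\in\CM R$ have $R$ as a direct summand, and set $\Lambda=\End_R(M)$. Suppose that either:
\begin{enumerate}
\item[(i)] $d\leq 3$ and $\gldim\Lambda\leq 3$; or
\item[(ii)] $R$ has an isolated singularity, $\Lambda\in\CM R$ and $\gldim\Lambda=d$.
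\end{enumerate}
Then for every $N\in\CM R$ there exists $N'\in\CM R$ with $\gldim\End_R(N\oplus N')<\infty$.
\end{theorem}

This covers complex quotient and toric singularities of dimension three, and isolated quotient singularities of any dimension. The closest earlier result is due to Dao--Iyama--Iyengar--Takahashi--Wemyss--Yoshino~\cite{DIITWY}, who enlarge a given noncommutative resolution by adding syzygies of suitable modules, such as modules of finite length. Their new summands are explicit but have a restricted form, whereas here $N$ is arbitrary. We do not compute the value of $\repdim R$, nor do we characterise its finiteness for nonreduced rings or in dimension three and above.

\medskip
\noindent\textbf{Conventions.}
Throughout, $(R,\mm,\kk)$ is a complete noetherian local ring, and $\md R$ is the category of finitely generated $R$-modules. An \emph{$R$-algebra} is assumed to be finitely generated as an $R$-module. Such an algebra $A$ is semiperfect, and its global dimension is the projective dimension of $A/\rad A$ on either side. The zero ring has finite global dimension. Write $\add X$ for the direct summands of finite direct sums of copies of $X$.

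\section{Background}

\subsection{Idempotents and global dimension}
The following criterion is standard; compare Auslander--Platzeck--Todorov~\cite{APT}.

\begin{lemma}
\label{lem:idempotent}
Let $e$ be an idempotent in an $R$-algebra $A$. Suppose that $eAe$ and $A/AeA$ have finite global dimension, and that $A/AeA$ has finite projective dimension over $A$ on one side. Then $A$ has finite global dimension.
\end{lemma}
\begin{proof}
By symmetry we may work with right modules. The hypotheses imply that every $A/AeA$-module has finite projective dimension over $A$. Set $S=A/\rad A$, and let $P_\bullet$ be a finite projective resolution of $Se$ over $eAe$. The natural map $P_\bullet\otimes_{eAe}eA\to S$ becomes a quasi-isomorphism after multiplication by $e$, so the homology of its cone consists of $A/AeA$-modules. Hence $S$ has finite projective dimension.
\end{proof}

\subsection{Orders of dimension one}
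We need two classical facts about orders, for which see Reiner~\cite[Sections~10 and~39]{Reiner}. We include proofs since we make no separability assumption.

\begin{lemma}
\label{lem:orders}
Let $t\in\mm$ be such that $R/tR$ is artinian. Let $B$ be an $R$-algebra on which $t$ acts injectively, and suppose that $\Sigma=B[t^{-1}]$ is semisimple. Set $J=\rad B$.
\begin{enumerate}
\item[(i)] Every chain of $R$-algebras $B\subseteq B_1\subseteq B_2\subseteq\dots$ in $\Sigma$ is eventually constant.
\item[(ii)] If $\{b\in\Sigma : bJ\subseteq J\}=B$ then $\gldim B\leq 1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $R$ is complete, its integral closure $O$ in the centre of $\Sigma$ is finite over $R$, and is a product of discrete valuation rings. The reduced trace of $\Sigma$ over its centre is nondegenerate and maps each $OB_j$ into $O$. Thus every $B_j$ lies in the dual lattice of $OB$, which is a noetherian $R$-module. This gives (i).

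For (ii), let $\epsilon\in B$ be a primitive idempotent. The right module $\epsilon\Sigma/\epsilon B$ is nonzero and is a union of submodules of finite length, so there exists $x\in\epsilon\Sigma\setminus\epsilon B$ with $xJ\subseteq\epsilon B$. The hypothesis rules out $xJ\subseteq\epsilon J$. As $\epsilon J$ is the unique maximal submodule of $\epsilon B$, we obtain $xJ=\epsilon B$. The right $B$-module $J$ is therefore a generator, so it is projective over its endomorphism ring $\{b\in \Sigma: bJ\subseteq J\}=B$. Thus $J$ is a projective left $B$-module.
\end{proof}

\subsection{Rational surface singularities}
Let $S$ be a complete normal local domain of dimension two with algebraically closed residue field. The objects of $\CM S$ are the reflexive modules. Write $\Omega\CM S$ for the category of modules $K$ that admit an embedding $K\subseteq S^n$ with $S^n/K\in\CM S$. It is closed under direct summands, and its objects are the duals of the special modules. The next result builds on work of Lipman~\cite{Lipman}, Wunram~\cite{Wunram} and Iyama--Wemyss~\cite{IW}.

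\begin{theorem}[{\cite[Corollary~3.3]{DITV}}]
\label{thm:DITV}
The following are equivalent: $S$ has a rational singularity; the class group $\Cl(S)$ is finite; $\Cl(S)$ is finitely generated; the category $\Omega\CM S$ has only finitely many indecomposable objects up to isomorphism.
\end{theorem}

\begin{corollary}[cf.\ \cite{IW}]
\label{cor:special}
If $S$ has a rational singularity, then there exists $M\in\CM S$ with $S$ as a direct summand such that $\gldim\End_S(M)\leq 3$.
\end{corollary}
\begin{proof}
Choose $M$ with $\add M=\Omega\CM S$. For $N\in\CM S$, generators of $\Hom_S(M,N)$ define a surjection $M^r\to N$, with kernel $K$ say. Embed $M^r$ in $S^n$ with quotient in $\CM S$. Then $S^n/K$ is an extension of $S^n/M^r$ by $N$, so $K\in\add M$. It follows that $\Hom_S(M,N)$ has projective dimension at most one over $\End_S(M)$. Every second syzygy over $\End_S(M)$ has this form, because $\CM S$ is closed under kernels.
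\end{proof}

\section{Reduction along a functor}

\subsection{Quotients and resolutions}
In this section, $\cC$ is an additive $R$-linear category whose morphism modules are finitely generated, and $F\colon\cC\to\md R$ is an $R$-linear functor. We call $\cC$ \emph{completable} if for each $X\in\cC$ there exists $Y\in\cC$ with $\gldim\End(X\oplus Y)<\infty$. This holds for $\cC$ if and only if it holds for $\cC^{\mathrm{op}}$.

Let $\Ker F$ be the full subcategory of objects $X$ with $FX=0$. Let $\cC/F$ be the category obtained from $\cC$ by factoring out the morphisms $f$ with $Ff=0$, so $F$ induces a faithful functor on $\cC/F$. We say that $F$ \emph{has resolutions} if for each $X\in\cC$ there is a finite complex $X\to X^0\to\dots\to X^n$ with every $X^i\in\Ker F$, such that
\begin{equation}
\label{eqn:resolution}
0\to\cC(X^n,Y)\to\dots\to\cC(X^0,Y)\to\cC(X,Y)\xrightarrow{\,F\,}\Hom_R(FX,FY)
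\end{equation}
is exact for all $Y\in\cC$.

\begin{lemma}
\label{lem:gluing}
Suppose that $F$ has resolutions. If $\Ker F$ and $\cC/F$ are completable, then so is $\cC$.
\end{lemma}
\begin{proof}
Let $X\in\cC$. After adding a summand we may assume that $\End_{\cC/F}(X)$ has finite global dimension. Take a complex as in \eqref{eqn:resolution}, and choose $M\in\Ker F$ with $X^0\oplus\dots\oplus X^n$ as a summand and with $\gldim\End(M)<\infty$. Set $W=M\oplus X$ and $A=\End(W)$, and let $e$ be the projection onto $M$. A morphism out of $X$ is killed by $F$ if and only if it factors through $X^0$, so $A/AeA\cong\End_{\cC/F}(X)$. For $Y=W$, the sequence \eqref{eqn:resolution} gives a finite projective resolution of the left $A$-module $A/AeA$. Now apply Lemma~\ref{lem:idempotent}.
\end{proof}

For a submodule $V\subseteq FX$, an \emph{$F$-quotient of $X$ by $V$} is a morphism $q\colon X\to I$ such that $Fq$ is surjective with kernel $V$, and such that every $g\colon X\to Z$ with $Fg(V)=0$ factors through $q$. Composites and finite direct sums of $F$-quotients are $F$-quotients. If $F$ is faithful then $q$ is an epimorphism, and $V$ determines $I$ up to isomorphism. We say that $F$ \emph{has quotients} if for every morphism $f\colon X\to Y$ there is an $F$-quotient of $X$ by $\ker Ff$. This property passes from $\cC$ to $\cC/F$.

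\begin{lemma}
\label{lem:subfunctor}
Let $F$ be faithful with quotients, and let $F'\subseteq F$ be one of the subfunctors
\[
F'Z=H^0_\mm(FZ)\qquad\text{or}\qquad F'Z=\bigcap_{h\colon Z\to Y}\ker Fh,
\]
where $Y\in\cC$ is fixed. For every $f\colon Z\to Z'$, the $F$-quotient of $Z$ by $\ker F'f$ exists and is an $F'$-quotient. In particular, $F'$ has quotients and resolutions.
\end{lemma}
\begin{proof}
There is a morphism $h$ out of $Z$ with $F'Z=\ker Fh$. In the first case its components are multiplication by generators of a large power of $\mm$, and in the second they are generators of $\cC(Z,Y)$. Thus $V=\ker F'f$ equals $\ker F(f,h)$, so there is an $F$-quotient $q\colon Z\to I$ by $V$. We have $F'I=F'Z/V$: in the first case because $V$ has finite length, and in the second because $h$ factors through $q$. Hence $q$ is an $F'$-quotient. Since $q$ is an epimorphism, the case $f=0$ gives \eqref{eqn:resolution} for $F'$ with $n=0$.
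\end{proof}

\subsection{The generically semisimple case}
The next proof adapts the chain of radicals used by Iyama~\cite{Iyama03,Iyama04}. The point is that $F$-quotients can take the place of images of module homomorphisms.

\begin{proposition}
\label{prop:lattices}
Let $F$ be faithful with quotients, and let $t\in\mm$ be such that $R/tR$ is artinian. Suppose that for all $X\in\cC$, the element $t$ acts injectively on $FX$ and the ring $\End(X)[t^{-1}]$ is semisimple. Then $\cC$ is completable.
\end{proposition}
\begin{proof}
Fix $X_0\in\cC$. Given $X_j$, set $B_j=\End(X_j)$ and $J_j=\rad B_j$. Generators of the $R$-module $J_j$ define a morphism $g\colon X_j^r\to X_j$. Let $q\colon X_j^r\to X_{j+1}$ be the $F$-quotient by $\ker Fg$, so $g=\iota q$ for a morphism $\iota\colon X_{j+1}\to X_j$ with $F\iota$ injective. Every element of $J_j$ factors through $\iota$. This applies to $t$, so the monomorphism $\iota$ becomes an isomorphism once $t$ is inverted. We use these isomorphisms to regard each $B_j$ as a subring of $\Sigma=B_0[t^{-1}]$.

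Let $b\in\Sigma$ satisfy $bJ_j\subseteq J_j$. Then $bg=gc$ for an $r\times r$ matrix $c$ over $R$. This matrix preserves $\ker Fg$, so $qc=b'q$ for some $b'\in B_{j+1}$, and $\iota b'=b\iota$. Therefore
\[
B_j\subseteq\{b\in\Sigma : bJ_j\subseteq J_j\}\subseteq B_{j+1},
\]
and Lemma~\ref{lem:orders} gives $\gldim B_m\leq 1$ for some $m$.

Set $W_j=X_j\oplus\dots\oplus X_m$. We show by descending induction on $j$ that $A=\End(W_j)$ has finite global dimension. Let $j<m$, and work in the idempotent completion of $\cC$, which is a Krull--Schmidt category. Let $L$ be an indecomposable summand of $X_j$ that does not lie in $\add W_{j+1}$. Its idempotent lies in $B_j\subseteq B_{j+1}$, so $\iota$ restricts to a monomorphism $L'\to L$ from a summand $L'$ of $X_{j+1}$. This is a radical morphism by the choice of $L$.

We claim that every radical morphism $h\colon X_l\to L\subseteq X_j$ with $l\geq j$ factors through $L'$. By construction there is an $F$-quotient $\pi\colon X_j^n\to X_l$. The components of $h\pi$ lie in $J_j$, so $h\pi=\iota h'$ for some $h'$. Since $F\iota$ is injective, $Fh'$ vanishes on $\ker F\pi$, so $h'=h''\pi$ for some $h''$. Thus $h=\iota h''$, and composing with the idempotent of $L$ proves the claim.

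Let $e\in A$ be the projection onto $W_{j+1}$. By the claim, the right $A$-module $A/AeA$ is a direct sum of simple modules, each of which is the cokernel of an injection $\Hom(W_j,L')\to\Hom(W_j,L)$ of projective modules. Lemma~\ref{lem:idempotent} completes the induction.
\end{proof}

\begin{example}
Let $\cC$ be the category of torsion-free modules over $R=\kk[[s^2,s^{2n+1}]]$, and let $F$ be the inclusion. Starting from $X_0=R$ we obtain $X_j\cong\kk[[s^2,s^{2(n-j)+1}]]$ for $0\leq j\leq n$. This is the chain of overrings that appears in the work of K\"onig~\cite{Konig} and Leuschke~\cite{Leuschke}.
\end{example}

\subsection{The reduction theorem}
To remove the semisimplicity hypothesis we use the dual form of Iyama's chain at the generic points of the support, and apply Proposition~\ref{prop:lattices} to each layer.

\begin{proposition}
\label{prop:faithful}
Let $F$ be faithful with quotients, and suppose that $\dim FX\leq 1$ for all $X\in\cC$. Then $\cC$ is completable.
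\end{proposition}
\begin{proof}
Consider first $F_0=H^0_\mm(F-)$. By Lemmas~\ref{lem:gluing} and~\ref{lem:subfunctor}, it is enough to treat $\cC/F_0$ with the functor $F_0$, and $\Ker F_0$ with the functor $F$. Both functors are faithful with quotients; for the latter, note that the $F$-quotient $I$ defined by $f\colon X\to Y$ satisfies $FI\subseteq FY$. We may therefore assume either that every $FZ$ has finite length, or that $H^0_\mm(FZ)=0$ for all $Z$.

Fix a nonzero object $X_0$, and let $\mathfrak{a}$ be the annihilator of $FX_0$. We may replace $R$ by $R/\mathfrak{a}$, and $\cC$ by the full subcategory of objects $Z$ with $\mathfrak{a}FZ=0$. Set $t=1$ in the finite length case, and otherwise let $t$ be a parameter of the one-dimensional ring $R$. In either case $R[t^{-1}]$ is artinian and $t$ acts injectively on every $FZ$. Let $\widetilde{\cC}$ be the idempotent completion of the category obtained from $\cC$ by inverting $t$. This is a Krull--Schmidt category. The functor $F[t^{-1}]$ extends to a faithful functor $\widetilde F$ on it, and $F$-quotients become $\widetilde F$-quotients because no $FZ$ has $t$-torsion.

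\smallskip
\noindent Step 1: the chain. Given $X_i$, let $\mathfrak{n}_i\subseteq\End(X_i)$ be the nilpotent ideal of endomorphisms that become radical in $\widetilde\cC$. Let $V_i\subseteq FX_i$ be the submodule killed by $\mathfrak{n}_i$. Generators of $\mathfrak{n}_i$ define $g\colon X_i\to X_i^r$ with $\ker Fg=V_i$, and we let $X_i\to X_{i+1}$ be the $F$-quotient by $V_i$. If $X_i\neq 0$ then $V_i\neq 0$, so the length of $\widetilde FX_i$ drops at each step until $X_m=0$. Set $W_i=X_i\oplus\dots\oplus X_m$. The induced morphism $X_{i+1}\to X_i^r$ is injective on $F$, so every object of $\add W_i\subseteq\widetilde\cC$ has a morphism to a power of $X_i$ that is injective on $\widetilde F$.

Let $\cG_i\subseteq\cC$ be the full subcategory of objects that lie in $\add W_i$ when viewed in $\widetilde\cC$. We have $X_0\in\cG_0$ and $\cG_m=0$, so it suffices to show that $\cG_i$ is completable if $\cG_{i+1}$ is. Define
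\[
F'Z=\bigcap_{h\colon Z\to W_{i+1}}\ker Fh.
\]
The same formula in $\widetilde\cC$ defines a subfunctor $\widetilde F'\subseteq\widetilde F$ that extends $F'[t^{-1}]$.

\smallskip
\noindent Step 2: the functor $\widetilde F'$ on $\add W_i$. Let $L\in\widetilde\cC$ be an indecomposable summand of $X_i$ that is not in $\add W_{i+1}$. Its idempotent preserves $V_i[t^{-1}]$, and hence descends to $X_{i+1}$. This gives an $\widetilde F$-quotient $L\to L^\flat$ by $V_L=\widetilde FL\cap V_i[t^{-1}]$, with $L^\flat\in\add X_{i+1}$. We have $V_L\neq 0$, for otherwise $L\cong L^\flat$.

Every radical morphism from $L$ to an object of $\add W_i$ kills $V_L$, as one sees by composing with the morphism to a power of $X_i$ from Step~1. All morphisms $L\to W_{i+1}$ are radical, so $V_L\subseteq\widetilde F'L$, and equality holds because $L^\flat\in\add W_{i+1}$. Since $\widetilde F'$ vanishes on $\add W_{i+1}$, we draw three conclusions:
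\begin{enumerate}
\item[(a)] $\widetilde F'$ kills all radical morphisms in $\add W_i$;
\item[(b)] an object $Z\in\cG_i$ satisfies $F'Z=0$ if and only if $Z\in\cG_{i+1}$;
\item[(c)] every $Z\in\add W_i$ has an $\widetilde F$-quotient $Z\to Z^\flat$ by $\widetilde F'Z$, with $Z^\flat\in\add W_{i+1}$.
\end{enumerate}

\smallskip
\noindent Step 3: the induction. Let $f\colon Z\to Z'$ be a morphism in $\cG_i$, and let $Z\to I$ be the quotient by $\ker F'f$ from Lemma~\ref{lem:subfunctor}. In the Krull--Schmidt category $\widetilde\cC$ we can write $f$ as the direct sum of an isomorphism with source $Z_1$ and a radical morphism with source $Z_2$. Then $\ker\widetilde F'f=\widetilde F'Z_2$ by (a), so (c) and the uniqueness of quotients give $I\cong Z_1\oplus Z_2^\flat$ in $\widetilde\cC$. Thus $I\in\cG_i$, and the restriction of $F'$ to $\cG_i$ has quotients and resolutions.

By (a), the endomorphism rings in $\cG_i/F'$ become semisimple when $t$ is inverted. So $\cG_i/F'$ is completable: this is immediate if $t=1$, and follows from Proposition~\ref{prop:lattices} otherwise. In view of (b), Lemma~\ref{lem:gluing} finishes the proof.
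\end{proof}

\begin{theorem}
\label{thm:reduction}
Suppose that $F\colon\cC\to\md R$ has quotients and resolutions, and that $\dim FX\leq 1$ for all $X\in\cC$. If $\Ker F$ is completable, then so is $\cC$.
\end{theorem}
\begin{proof}
Proposition~\ref{prop:faithful} applies to $\cC/F$, so this follows from Lemma~\ref{lem:gluing}.
\end{proof}

\section{Completing a prescribed module}

\subsection{Endomorphism rings of global dimension three}
If $M\in\md R$ has $R$ as a summand and $\Lambda=\End_R(M)$, then $H:=\Hom_R(M,-)$ is a fully faithful functor from $\md R$ to right $\Lambda$-modules which identifies $\add M$ with the finitely generated projective modules. The next result contains Theorem~\ref{thm:higher}(i).

\begin{proposition}
\label{prop:three}
Let $R$ be a normal domain of dimension at most three, and let $M$ be a reflexive module with $R$ as a summand such that $\gldim\End_R(M)\leq 3$. The category of reflexive $R$-modules is completable. If $M\in\CM R$, then $\CM R$ is completable.
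\end{proposition}
\begin{proof}
Let $\cC$ be the category in question. It contains $\add M$ and is closed under extensions. We apply Theorem~\ref{thm:reduction} to
\[
F\colon\cC^{\mathrm{op}}\longrightarrow\md R,\qquad FN=\Ext^1_\Lambda(HN,\Lambda).
\]
The modules $M$ and $N$ are free at primes of height at most one, so $\dim FN\leq 1$. A reflexive module $N$ is the kernel of a map of free modules, so $HN$ is a second syzygy and $\pd_\Lambda HN\leq 1$. Thus there is an exact sequence
\begin{equation}
\label{eqn:twoterm}
0\longrightarrow M_1\longrightarrow M_0\longrightarrow N\longrightarrow 0
\end{equation}
with $M_0,M_1\in\add M$ that remains exact under $H$. If $f\colon Y\to N$ satisfies $Ff=0$, then the class of this sequence pulls back to zero in $\Ext^1_\Lambda(HY,HM_1)$, so $f$ factors through $M_0$. Hence \eqref{eqn:twoterm} shows that $F$ has resolutions. Taking $f$ to be the identity shows that $\Ker F=\add M$, which is completable.

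To construct quotients, let $V\subseteq FN$ be a $\Lambda$-submodule, and represent generators of $V$ by a map $M_1\to M^n$. The pushout of \eqref{eqn:twoterm} along this map is a sequence
\[
0\longrightarrow M^n\longrightarrow N_V\longrightarrow N\longrightarrow 0
\]
in $\cC$ that remains exact under $H$. The long exact sequence of $\Ext_\Lambda(-,\Lambda)$ gives $FN_V=FN/V$. If $g\colon Z\to N$ satisfies $Fg(V)=0$, then the class of this sequence pulls back to zero in $\Ext^1_\Lambda(HZ,\Lambda^n)$, so $g$ lifts to $N_V$. Thus $N_V\to N$ is an $F$-quotient in $\cC^{\mathrm{op}}$.
\end{proof}

\subsection{Passing to the normalisation}

\begin{proposition}
\label{prop:surfaces}
Let $R$ be reduced of dimension at most two, with $\kk$ algebraically closed. Suppose that the normalisation of $R/\pp$ has a rational singularity for every prime $\pp$ with $\dim R/\pp=2$. Then $\md R$ is completable. If $R$ is Cohen--Macaulay of dimension two, then $\CM R$ is completable.
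\end{proposition}
\begin{proof}
For $X\in\md R$, let $TX$ be the largest submodule of dimension at most one. For $V\subseteq TX$ the map $X\to X/V$ is a $T$-quotient, and $X\to X/TX$ shows that $T$ has resolutions. By Theorem~\ref{thm:reduction}, the first statement reduces to the completability of $\Ker T$. This category is zero if $\dim R\leq 1$, so assume that $\dim R=2$.

Let $K$ be the product of the fraction fields of the two-dimensional domains $R/\pp$, and let $S\subset K$ be the product of their normalisations. Since $R$ is reduced, each $X\in\Ker T$ embeds in $K\otimes_R X$. Write $X^\natural\subseteq K\otimes_RX$ for the reflexive hull of the $S$-module $SX$. This is a finitely generated $R$-module, and every $f\colon X\to Y$ in $\Ker T$ extends uniquely to $f^\natural\colon X^\natural\to Y^\natural$. Define
\[
F\colon\Ker T\longrightarrow\md R,\qquad FX=X^\natural/X.
\]
We have $\dim FX\leq 1$. Moreover, $Ff=0$ if and only if $f^\natural(X^\natural)\subseteq Y$, so the inclusion $X\to X^\natural$ shows that $F$ has resolutions. Given any $f\colon X\to Y$, set
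\begin{equation}
\label{eqn:I}
I=\ker\big(X^\natural\xrightarrow{\,f^\natural\,}Y^\natural/Y\big).
\end{equation}
Then $X\subseteq I\subseteq X^\natural$, so $I^\natural=X^\natural$, and $I/X=\ker Ff$. A map $g\colon X\to Z$ satisfies $Fg(I/X)=0$ if and only if $g^\natural(I)\subseteq Z$. Hence $X\to I$ is an $F$-quotient. Finally, $\Ker F$ is the category of reflexive $S$-modules, which is completable by Corollary~\ref{cor:special} and Proposition~\ref{prop:three} applied to each factor of $S$. Theorem~\ref{thm:reduction} gives the first statement.

For the second, restrict $F$ to $\CM R\subseteq\Ker T$. This subcategory contains $\Ker F$, so we need only check that the module $I$ from \eqref{eqn:I} lies in $\CM R$ when $X$ and $Y$ do. We have $H^0_\mm(Y^\natural/Y)\subseteq H^1_\mm(Y)=0$. Since $X^\natural/I$ embeds in $Y^\natural/Y$, it follows that $H^1_\mm(I)\cong H^0_\mm(X^\natural/I)=0$, and hence $I\in\CM R$.
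\end{proof}

\subsection{Isolated singularities}
In higher dimensions we remove the intermediate local cohomology of $HN$ one degree at a time. The modification used at each stage is in the spirit of Horrocks~\cite{Horrocks}.

\begin{proof}[Proof of Theorem~\ref{thm:higher}]
Proposition~\ref{prop:three} deals with (i), so assume (ii). For $2\leq s\leq d$ set
\[
\cC_s=\{N\in\CM R : \depth_R HN\geq s\},
\]
so $\cC_2=\CM R$. If $N\in\cC_d$ is nonzero, then factoring out a system of parameters raises $\pd_\Lambda HN$ by $d$, so $HN$ is projective. Thus $\cC_d=\add M$ is completable. For $2\leq s<d$, define $F$ on $\cC_s$ by $FN=H^s_\mm(HN)$. This module has finite length by local duality, since $HN$ is locally free on the punctured spectrum. As $\Ker F=\cC_{s+1}$, it suffices by Theorem~\ref{thm:reduction} to show that $F$ has quotients and resolutions.

Let $N\in\cC_s$ and let $V\subseteq FN$ be a $\Lambda$-submodule. For a $\Lambda$-module $Y$ of depth at least $s$, the isomorphism $\mathbf{R}\!\Hom_\Lambda(V,Y)\cong\mathbf{R}\!\Hom_\Lambda(V,\mathbf{R}\Gamma_\mm Y)$ gives
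\begin{equation}
\label{eqn:ext}
\Ext^j_\Lambda(V,Y)=0\ \text{ for } j<s,\qquad \Ext^s_\Lambda(V,Y)\cong\Hom_\Lambda(V,H^s_\mm(Y)).
\end{equation}
Choose a projective resolution $HM_\bullet\to V$ with $M_j\in\add M$, and let $U$ be the image of $HM_{s-1}\to HM_{s-2}$. Since $\depth\Lambda=d$, the only nonzero local cohomology of $U$ in degrees less than $d$ is $H^{s-1}_\mm(U)\cong V$. By \eqref{eqn:ext}, the inclusion $V\subseteq FN$ is a class in $\Ext^s_\Lambda(V,HN)\cong\Ext^1_\Lambda(U,HN)$, and so defines an extension
\begin{equation}
\label{eqn:horrocks}
0\longrightarrow HN\longrightarrow X\longrightarrow U\longrightarrow 0.
\end{equation}
The connecting map $H^{s-1}_\mm(U)\to H^s_\mm(HN)$ is this inclusion up to sign. Therefore $\depth X\geq s$ and $H^s_\mm(X)=FN/V$.

We claim that $X\cong HN_V$ for some $N_V\in\cC_s$. Let $e\in\Lambda$ be the projection onto the summand $R$. We have $Ve\subseteq H^s_\mm(N)=0$, so the complex $\dots\to M_1\to M_0\to 0$ is exact. The kernel of a surjection in $\CM R$ lies in $\CM R$, so $Ue\in\CM R$, and then $N_V:=Xe$ lies in $\CM R$ by \eqref{eqn:horrocks}. The kernel and cokernel of the natural map $X\to HN_V$ are modules over $\Lambda/\Lambda e\Lambda$, which has finite length because $M$ is locally free on the punctured spectrum. Both $X$ and $HN_V$ have depth at least two, so this map is an isomorphism as claimed.

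For $Z\in\cC_s$, applying $\Hom_\Lambda(-,HZ)$ to \eqref{eqn:horrocks} gives an exact sequence
\[
0\to\Hom_\Lambda(U,HZ)\to\Hom_R(N_V,Z)\to\Hom_R(N,Z)\to\Hom_\Lambda(V,FZ),
\]
in which the last map sends $g$ to $\pm Fg\vert_V$. Thus $N\to N_V$ is an $F$-quotient. In addition, the vanishing in \eqref{eqn:ext} shows that
\[
0\to\Hom_R(M_0,Z)\to\dots\to\Hom_R(M_{s-2},Z)\to\Hom_\Lambda(U,HZ)\to 0
\]
is exact. Splicing the two sequences for $V=FN$, we see that the complex $N\to N_V\to M_{s-2}\to\dots\to M_0$ satisfies \eqref{eqn:resolution}. So $F$ has resolutions.
\end{proof}

\begin{example}
Let $G\subset\operatorname{GL}(d,\mathbb{C})$ be a finite subgroup without quasireflections, and set $M=\mathbb{C}[[x_1,\dots,x_d]]$ and $R=M^G$. Then $\End_R(M)$ is the skew group algebra $M*G$, which lies in $\CM R$ and has global dimension $d$. Theorem~\ref{thm:higher} applies if $d\leq 3$, or if $G$ acts freely away from the origin. It also applies to the completion of a normal toric threefold at a torus-fixed point, because the sum of the conic modules is a Cohen--Macaulay generator whose endomorphism ring has global dimension three~\cite{FMS}.
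\end{example}

\section{The class group obstruction following Dao--Iyama--Takahashi--Vial}

It remains to prove that our conditions are necessary. The idea of using Grothendieck groups for this purpose comes from~\cite{DITV}. We require a version that applies at an arbitrary prime.

\begin{lemma}
\label{lem:classgroup}
Let $M\in\md R$ satisfy $\gldim\End_R(M)<\infty$, and let $\pp$ be a prime such that the residue field of $R_\pp$ is a direct summand of $M_\pp$. Then the normalisation $S$ of $R/\pp$ has finitely generated class group.
\end{lemma}
\begin{proof}
Choose $f\notin\pp$ such that $D=(R/\pp)_f$ is regular and is a direct summand of $M_f$. The ring $A=\End_R(M)$ is semiperfect of finite global dimension, so $G_0(A)=K_0(A)$ is finitely generated. The same is true of its quotient $G_0(A_f)=K_0(A_f)$, which is the split Grothendieck group of $\add M_f$. The additive functor $X\mapsto X/\pp X$ defines a homomorphism from this group to $G_0(D)=K_0(D)$. It is surjective, because every finitely generated projective $D$-module lies in $\add M_f$. Hence $\Pic(D)$ is finitely generated. The kernel of the restriction $\Cl(S)\to\Pic(D)$ is generated by the finitely many height one primes containing $f$, and the result follows.
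\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:surfaces} shows that (iii) implies (ii), and taking $N=R\oplus\omega$ shows that (ii) implies (i). If (i) holds, then Lemma~\ref{lem:classgroup} applies to each minimal prime of $R$, so (iii) follows from Theorem~\ref{thm:DITV}.
\end{proof}

\begin{example}
Let $C\subset\mathbb{P}^2_\kk$ be a reduced curve with equation $\phi$ over an algebraically closed field, and set $R=\kk[[x,y,z]]/(\phi)$. The normalisation of $R$ is a product of completed cones over the normalised components of $C$. Thus $\repdim R$ is finite if and only if every component of $C$ is a rational curve, however bad the singularities of $C$ may be.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Proposition~\ref{prop:surfaces} shows that (ii) implies (i). Conversely, assume (i) and apply it to the modules $R/\pp$ with $\dim R/\pp=2$. By Lemma~\ref{lem:classgroup} and Theorem~\ref{thm:DITV}, the normalisation of each such $R/\pp$ has a rational singularity and finite class group. We must therefore only rule out $\dim R\geq 3$.

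In that case $R$ has a quotient that is a domain of dimension three. By Cohen's structure theorem this domain is a finite extension of a complete regular local ring $Q$ with residue field $\kk$. Choose $\phi\in Q$ whose initial form defines a smooth cubic $E\subset\mathbb{P}^2_\kk$. The ring $Q'=Q/(\phi)$ is a normal domain because its associated graded ring is one, and the blow-up $X$ of its maximal ideal is regular with exceptional divisor $E$. There is no obstruction to extending a line bundle to the thickenings of a curve, so $\Pic(X)\to\Pic(E)$ is surjective by Grothendieck's existence theorem. Hence $\Cl(Q')=\Pic(X)/\mathbb{Z}[E]$ maps onto $\Pic(E)/\mathbb{Z}[\mathcal{O}_E(1)]$. This group contains $\Pic^0(E)$, so no positive integer annihilates $\Cl(Q')$.

By lying over, there is a prime $\pp\subset R$ such that $R/\pp$ is a finite extension of $Q'$, of degree $n$ say. Let $S$ be its normalisation. The composite $\Cl(Q')\to\Cl(S)\to\Cl(Q')$ of pullback and norm is multiplication by $n$. Since $\Cl(S)$ is finite, the integer $n\lvert\Cl(S)\rvert$ annihilates $\Cl(Q')$. This contradiction shows that $\dim R\leq 2$.
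\end{proof}

\begin{remark}
The hypothesis $\dim FX\leq 1$ in Theorem~\ref{thm:reduction} cannot be relaxed to $\dim FX\leq 2$. The identity functor of $\md Q'$ has quotients and resolutions, and its kernel is zero, yet $\md Q'$ is not completable.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Auslander}
M.~Auslander.
\newblock {\em Representation dimension of Artin algebras}.
\newblock Queen Mary College Mathematics Notes, London, 1971.

\bibitem{APT}
M.~Auslander, M.~I. Platzeck, and G.~Todorov.
\newblock Homological theory of idempotent ideals.
\newblock {\em Trans. Amer. Math. Soc.}, 332(2):667--692, 1992.

\bibitem{DFI}
H.~Dao, E.~Faber, and C.~Ingalls.
\newblock Noncommutative (crepant) desingularizations and the global spectrum of commutative rings.
\newblock {\em Algebr. Represent. Theory}, 18(3):633--664, 2015.

\bibitem{DIITWY}
H.~Dao, O.~Iyama, S.~B. Iyengar, R.~Takahashi, M.~Wemyss, and Y.~Yoshino.
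\newblock Noncommutative resolutions using syzygies.
\newblock {\em Bull. Lond. Math. Soc.}, 51(1):43--48, 2019.

\bibitem{DITV}
H.~Dao, O.~Iyama, R.~Takahashi, and C.~Vial.
\newblock Non-commutative resolutions and Grothendieck groups.
\newblock {\em J. Noncommut. Geom.}, 9(1):21--34, 2015.

\bibitem{FMS}
E.~Faber, G.~Muller, and K.~E. Smith.
\newblock Non-commutative resolutions of toric varieties.
\newblock {\em Adv. Math.}, 351:236--274, 2019.

\bibitem{Horrocks}
G.~Horrocks.
\newblock Vector bundles on the punctured spectrum of a local ring.
\newblock {\em Proc. London Math. Soc. (3)}, 14:689--713, 1964.

\bibitem{Iyama03}
O.~Iyama.
\newblock Finiteness of representation dimension.
\newblock {\em Proc. Amer. Math. Soc.}, 131(4):1011--1014, 2003.

\bibitem{Iyama04}
O.~Iyama.
\newblock Representation dimension and Solomon zeta function.
\newblock In {\em Representations of finite dimensional algebras and related topics in Lie theory and geometry}, volume~40 of {\em Fields Inst. Commun.}, pages 45--64. Amer. Math. Soc., 2004.

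\bibitem{Iyama07}
O.~Iyama.
\newblock Auslander correspondence.
\newblock {\em Adv. Math.}, 210(1):51--82, 2007.

\bibitem{IW}
O.~Iyama and M.~Wemyss.
\newblock The classification of special Cohen--Macaulay modules.
\newblock {\em Math. Z.}, 265(1):41--83, 2010.

\bibitem{Konig}
S.~K\"onig.
\newblock Every order is the endomorphism ring of a projective module over a quasi-hereditary order.
\newblock {\em Comm. Algebra}, 19(8):2395--2401, 1991.

\bibitem{Leuschke}
G.~J. Leuschke.
\newblock Endomorphism rings of finite global dimension.
\newblock {\em Canad. J. Math.}, 59(2):332--342, 2007.

\bibitem{Lipman}
J.~Lipman.
\newblock Rational singularities, with applications to algebraic surfaces and unique factorization.
\newblock {\em Inst. Hautes \'Etudes Sci. Publ. Math.}, 36:195--279, 1969.

\bibitem{Reiner}
I.~Reiner.
\newblock {\em Maximal orders}.
\newblock Academic Press, London, 1975.

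\bibitem{Wunram}
J.~Wunram.
\newblock Reflexive modules on quotient surface singularities.
\newblock {\em Math. Ann.}, 279(4):583--598, 1988.

\end{thebibliography}

\end{document}
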